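\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}

\title{Infinitely many constant mean curvature surfaces enclosing any given volume, and mass constrained Allen--Cahn equations on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

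\begin{document}
\maketitle

\begin{abstract}
We prove that every closed Riemannian three-manifold contains infinitely many closed embedded constant mean curvature surfaces enclosing any prescribed volume. No assumption is made on the metric, and the surfaces need not be connected. This settles in dimension three a conjecture of Mazurowski and Zhou, which asks for two such surfaces, and the half-volume analogue of Yau's conjecture. It follows that, for every mass and a generic metric, the number of solutions of the mass constrained Allen--Cahn equation tends to infinity as the diffusion parameter tends to zero. The surfaces consist of small spheres joined by necks, and fill any fraction of the manifold below $\pi/6$.
\end{abstract}

\emph{2020 Mathematics Subject Classification:} 53A10, 53C42, 35B25, 49Q20.

\emph{Key words and phrases:} constant mean curvature, volume constraint, gluing, Allen--Cahn equations, stressed frameworks.

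\section{Introduction}

Let $(M,g)$ be a smooth, closed, connected Riemannian three-manifold of volume $|M|$, and let $W(u)=u^2(1-u)^2$. Given $m\in(0,|M|)$ and $\eps>0$, the mass constrained Allen--Cahn equation is
\begin{equation}\label{AC}
-\eps\Delta u+\frac1\eps W'(u)=\lambda,\qquad \int_M u\,dv_g=m,
\end{equation}
with unknowns $u$ and $\lambda\in\R$. Its solutions are the constrained critical points of
\[
\mathcal E_\eps(u)=\int_M\Big(\frac\eps2|\nabla u|^2+\frac1\eps W(u)\Big)dv_g .
\]
As $\eps\to0$ these energies $\Gamma$-converge to a multiple of the perimeter \cite{Mo}. The limit problem is therefore to find \emph{CMC domains} of volume $m$, that is, smooth open sets whose boundary has constant mean curvature. The boundary is embedded and may be disconnected. Its mean curvature, normalized to be $2$ for the unit ball, must have the same value on all components.

An isoperimetric region is one solution, and the basic question is how many others there are. For small volumes one can perturb geodesic spheres \cite{Ye,PX}. In the same regime, Benci et al.\ \cite{BNOP} bounded the number of solutions of \eqref{AC} from below by topological invariants of $M$. Corona, Nardulli, Oliver-Bonafoux, Orlandi and Piccione \cite{CNOOP}, whose work is our starting point, did so on manifolds with boundary. These bounds are finite and require $m$ to be small.

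Without the constraint much more is known. There are infinitely many minimal surfaces, as conjectured by Yau and proved by Song \cite{So}, and the number of Allen--Cahn solutions diverges as $\eps\to0$ \cite{GG}. Both results use the symmetry that exchanges the two phases. The constraint destroys this symmetry unless $m=|M|/2$. For that value Mazurowski and Zhou \cite{MZ} obtained infinitely many almost embedded, possibly disconnected, solutions in dimensions three to five, provided the metric is generic or has positive Ricci curvature. The statement for all metrics is \cite[Conjecture 1.3]{Ta}. For general $m$, Mazurowski and Zhou conjectured that there are at least \emph{two} solutions \cite[\S1.2]{MZ}. The min-max theory of \cite{ZZ} prescribes the mean curvature but does not control the volume.

We prove both conjectures in dimension three, in a stronger form.

\begin{theoremletter}\label{A}
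For every $(M,g)$ and every $m\in(0,|M|)$ there are CMC domains $\Omega_1,\Omega_2,\dots$ of volume $m$ with $\operatorname{area}(\partial\Omega_k)\to\infty$.

More precisely, if $m<\frac\pi6|M|$, then for every large $H$ there is a CMC domain of volume $m$ whose boundary has mean curvature $H+O(1)$ and area $(\frac32+o(1))mH$.
\end{theoremletter}

Since $\pi/6>1/2$, the first assertion follows from the second by taking complements.

\begin{theoremletter}\label{B}
Fix $M$ and $m>0$. For a $C^\infty$-residual set of metrics of volume greater than $m$, the domains in Theorem~\ref{A} can be chosen with the following property. For each $k$ and all sufficiently small $\eps$, problem \eqref{AC} has a solution $u_{\eps,k}$, and $u_{\eps,k}\to\mathbf 1_{\Omega_k}$ locally uniformly in $M\setminus\partial\Omega_k$. In particular, the number of solutions of \eqref{AC} tends to infinity as $\eps\to0$.
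\end{theoremletter}

\begin{remark}
Our surfaces have many components. In a homogeneous manifold one could simply take many congruent small spheres. In a general metric this is impossible, because small, nearly round CMC spheres occur only near critical points of the scalar curvature \cite{Ye}. Each of our components extends through the whole of $M$, and its genus tends to infinity with $H$.
\end{remark}

The proof is a gluing construction. Joining spheres along a balanced graph goes back to Kapouleas \cite{Ka}. We use the flux of Korevaar, Kusner and Solomon \cite{KKS}, and we match Cauchy data as Mazzeo and Pacard do \cite{MP}. The closest earlier works are those of Butscher and Mazzeo \cite{BM} and Butscher \cite{Bu}. Under symmetry or non-degeneracy hypotheses they glue small spheres along curves in a Riemannian manifold, and they identify the gradient of the scalar curvature as a force acting on the spheres. Their surfaces condense on a fixed network of curves, so the compact ones enclose a volume tending to zero. What is new here is a network that exists in every metric and fills more than half of the manifold. Its stability rests on the idea of prestress from rigidity theory \cite{CW}.

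We do not treat higher dimensions or manifolds with boundary, and we do not know whether the surfaces can be taken connected.

\section{Sketch of the proofs}

Join spheres of radius $r$ by catenoidal necks. A neck of radius $\tau r$ behaves like a spring of tension $\tau$ and length about $r(2+2\tau|\log\tau|)$. Proposition~\ref{glue} reduces the CMC equation to the equilibrium of a network of such springs. Its error bounds depend neither on the number of spheres nor on the ratios of the neck sizes.

The springs can only pull, so the network must be anchored by a structure that spans $M$. They are also almost inextensible, so the integer number of spheres along each path matters. We fix a small $\eta$, put $K\approx\eta^{-3/2}$, let $r\to0$, and use the following design.

Nearly all the spheres lie on parallel \emph{strings} of length $\eta$ and tension $\tau_3=r|\log r|^{-1/4}$. The strings are stretched between consecutive spheres of two \emph{cables} of tension $\tau_2\approx1/K$, and with them form a \emph{sheet}. A stack of $K$ sheets is held at its corners by four short \emph{combs}. These are tied by \emph{ropes} to a private copy of a rigid stationary geodesic net, the \emph{frame}. The result is a \emph{unit}, and each unit gives one component of the surface. Stacks placed side by side have almost the density $\pi/6$ of the cubic packing.

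Three relations between the scales make this work.
\begin{enumerate}
\item We have $\tau_3/r\to0$, so the strings hardly bend the cables. But $\tau_3|\log\tau_3|/r\to\infty$, so a small relative change of tension changes the length of a string by a whole sphere.
\item The gap between neighbouring strings is about $\tau_2|\log\tau_2|$ radii. This exceeds all the errors, which are $O(\eta^{3/2})$.
\item There are only $O(\eta^{1/2}/r)$ units, while two random segments come within $O(r)$ of each other with probability $O(r)$. Hence most randomly displaced copies of the frame meet no other copy.
\end{enumerate}
The equilibrium equations and the volume constraint are solved together by Brouwer's theorem. Theorem~\ref{B} then follows from a perturbation of the metric and a theorem of Pacard and Ritor\'e \cite{PR}.

\section{Proof of Theorem \ref{A}}

\subsection{Notation}

Let $m<\frac\pi6|M|$. We make our choices in the order
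\[
\gamma,\quad \beta,\quad \text{the frame},\quad \sigma\text{ and }w_1,\quad \tau_0,\quad \eta,\quad r,
\]
each number being small in terms of the earlier choices. We set
\[
K=\lceil\eta^{-3/2}\rceil,\quad \mu=|\log r|^{-1/4},\quad \tau_1=w_1\tau_0,\quad \tau_2=\gamma\tau_1/K,\quad \tau_3=\mu r .
\]
The constants $c$, $C$ and those in $O(\cdot)$ are independent of $\eta$ and $r$. Those in $C_\eta$ and $O_\eta(\cdot)$ may depend on $\eta$, and $o(1)$ refers to $r\to0$. In a small term such as $O(\gamma^2)$, $C\beta$ or $C\sqrt{\tau_0}$, the constant depends only on choices made before the displayed parameter.

After multiplying $g$ by a large constant, the injectivity radius exceeds $100$ and $|\nabla^k\mathrm{Rm}|\le\beta$ for $k\le10$. We may also assume that $M$ contains disjoint \emph{boxes}, with coordinates $y\in[-1-\gamma,1+\gamma]^3$, such that:
\begin{itemize}
\item the metric is $C\beta$-close in $C^5$ to the Euclidean one;
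\item the $y_2$-lines are unit speed geodesics orthogonal to the level sets of $y_2$;
\item the cubes $[-1,1]^3$ have total volume at least $(1-C\gamma)|M|$.
\end{itemize}
Indeed, before rescaling, cover most of $M$ by disjoint almost isometric charts. After rescaling, take Fermi coordinates at the points of a grid of step $2+4\gamma$ in each chart.

Lengths are measured in $g_r=r^{-2}g$, except in Section~\ref{sframe} and where we write ``$g$-distance''. The unduloid of mean curvature $2$ and flux $2\pi\tau$ has period
\[
p(\tau)=\int_0^{2\pi}\big(\tfrac14\cos^2\theta+\tau\sin^2\theta\big)^{1/2}d\theta .
\]
As $\tau\to0$,
\begin{equation}\label{period}
p(\tau)=2+2\tau|\log\tau|+O(\tau),\qquad p'(\tau)=2|\log\tau|+O(1),\qquad p''(\tau)=O(1/\tau).
\end{equation}
For a small vector $F\ne0$ put $V(F)=p(|F|)F/|F|$.

\subsection{Reduction to a network of springs}

All constants in this subsection are universal unless a dependence is shown.

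Let $(y,z)\in\R^2\times\R$ be normal coordinates of $g_r$ at a point $c$, and let $R=|y|$. Call a function on a circle \emph{high} if its Fourier modes $0,\pm1$ vanish. Fix a small $\rho$. For small high $h^\pm\in C^{2,1/2}$ and small $r$, the implicit function theorem gives unique functions $\varphi^\pm$ on $\{R\le\rho\}$, close to $1-\sqrt{1-R^2}$, with the following properties. They vanish at $0$ together with their gradients, their boundary values have high parts $h^\pm$, and the boundaries of $\{\pm z>\varphi^\pm\}$ have mean curvature $2$. We call these two graphs the \emph{discs}.

\begin{lemma}\label{neck}
There are $\rho,\tau_*>0$ such that, for $r^2\le\tau\le\tau_*$ and small $h^\pm$, there is an embedded annulus of mean curvature $2$ with the following properties. It depends smoothly on $\tau$, $h^\pm$ and the metric, and equivariantly under the symmetries of the catenoid.
\begin{enumerate}[(i)]
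\item In $\{R\le20\tau\}$ it is close, at scale $\tau$, to the catenoid of waist radius $\tau$. Let $\Gamma$ be its waist curve, $\Delta$ the cone over $\Gamma$, and $n_\Gamma,n_\Delta$ their upward Euclidean conormal and normal. Then $\int_\Gamma n_\Gamma-2\int_\Delta n_\Delta=2\pi\tau\,\partial_z$.
\item In $\{20\tau\le R\le\rho\}$ it consists of graphs $\pm z=\tau|\log\tau|+\varphi^\pm+v^\pm$, where $|v^\pm|\le C\tau|\log R|$ and $|\nabla v^\pm|\le C\tau/R$. On $\{\rho/2\le R\le\rho\}$, the functions $v^\pm$ and their derivatives with respect to $h^\pm$ and $c$ are $O(\tau)$ in $C^{2,1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parametrize the catenoid by $\mathbf x=\tau(\cosh s\,e^{i\theta},s)$, with $R=\tau\cosh s\le\rho$. Let $\nu$ be its normal pointing towards the axis. Choose a symmetric field $\mathbf v$ with $\ip{\mathbf v}{\nu}=1$, equal to $\nu$ for $|s|\le1$ and vertical for $|s|\ge2$. Put $\mathcal H(w)=R^2(H(\mathbf x+w\mathbf v)-2)$. Let $\|\cdot\|_X$ be the $C^{2,1/2}$ norm in $(s,\theta)$ with weight $R$, so that $|w|\le R\|w\|_X$. Let $\|\cdot\|_Y$ be the $C^{0,1/2}$ norm with weight $\tau+R^2/\rho$. The constants below do not depend on $\rho$ until it is fixed.

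Let $w_0=\chi(|s|)\tanh|s|\,\varphi^\pm$ on $\{\pm s\ge0\}$, where $\chi$ passes from $0$ to $1$ on $[2,3]$. For $|s|\le3$ we have $\mathcal H(w_0)=O(\tau^2)$. For $|s|\ge3$ the surface is the graph of $\pm(\tau|s|+\varphi^\pm)$. The Euclidean mean curvature of a graph $v$ is $a^{kl}(\nabla v)\partial_{kl}v$, with $a^{kl}$ even. The first two derivatives of $\tau|s|$ are $O(\tau/R)$ and $O(\tau/R^2)$, and those of $\varphi^\pm$ are $O(R)$ and $O(1)$. So the cross terms are $O(\tau+\tau^2/R^2)$. The metric is $\delta+O(r^2(R^2+z^2))$, and contributes a further $O(r^2\tau|\log\tau|)=O(\tau)$. Hence $\|\mathcal H(w_0)\|_Y\le C\tau$. The same computation applies to the derivatives in $h^\pm$ and $c$.

Let $\mathcal J=\partial_s^2+\partial_\theta^2+2\operatorname{sech}^2s$. We solve $\mathcal Jw=f$, with the high part of $w$ vanishing on the boundary and with Cauchy data $d$ at $s=0$ for the modes $0,\pm1$. Then
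\begin{equation}\label{Jinv}
\|w\|_X\le C(\|f\|_Y+|d|/\tau).
\end{equation}
Indeed, the $L^2(S^1)$ norm $\psi$ of the high part satisfies $\psi''\ge2\psi-CR\|f\|_Y$, so a multiple of $\cosh s$ is a barrier. For the low modes the homogeneous solutions are $\tanh s$, $1-s\tanh s$ and $\operatorname{sech}s$, $\sinh s+s\operatorname{sech}s$. The kernels in the variation of constants formula are $O(e^{|s|-|s'|})$, and $\int(\tau/R+R/\rho)\,ds\le C$. Schauder estimates complete \eqref{Jinv}.

Three of the six Cauchy data correspond to translations: the derivative of the mode $0$ and the values of the modes $\pm1$. We set them equal to zero. The linearized flux is $\pm\int(w\,\partial_s\nu-\nu\,\partial_sw)\,d\theta$, which is an invertible function of the other three. The identity in (i) thus prescribes them as a function of $w$ of size $O(\tau^2+\tau\|w\|_X^2)$, with the corresponding Lipschitz bound.

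On a ball $\|w\|_X\le C\tau$, rescaling by $1/R$ shows that $D\mathcal H(w_0+w)-\mathcal J$ has coefficients $O(R)$. Its norm from $X$ to $Y$ is therefore $O(\rho)$. Fix $\rho$ small. The contraction principle solves $\mathcal H(w_0+w)=0$ together with the flux identity, and $w$ and its derivatives in $h^\pm,c$ are $O(\tau)$ in $X$. Finally, $\tau|s|=\tau|\log\tau|+\tau\log(R+\sqrt{R^2-\tau^2})$, which gives (ii).
\end{proof}

Consider a finite simple graph without isolated vertices. We call its vertices \emph{nodes} and its edges \emph{links}, and orient each link. A \emph{configuration} assigns a point $x_i\in M$ to each node and a \emph{force} $F_{ij}\in T_{x_i}M$ to each link $ij$. We let $F_{ji}$ be minus the parallel transport of $F_{ij}$ to $x_j$, and put $\bar\tau_i=\max_j|F_{ij}|$. The configuration is \emph{admissible} if $\dist(x_i,x_j)\le3$ and $r^2\le|F_{ij}|\le\tau_*$ for all links, and if the forces at each node make mutual angles of at least $70^\circ$.

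\begin{proposition}\label{glue}
If $\tau_*$ is small, there are a smooth vector field $\Phi$ with $|\Phi|_g\le C$, and vectors $E_{ij},N_i\in T_{x_i}M$ depending continuously on $r$ and on the admissible configuration, such that the following holds. Put $\Phi_r=r^4\Phi$, a field of $g_r$-length $O(r^3)$.
\begin{enumerate}[(a)]
\item $|E_{ij}|\le C(\bar\tau_i+\bar\tau_j)$.
\item Let $i_0,\dots,i_\ell$ be a path whose forces have length at least $\tau_-$, and let $\vartheta\ge r^2$. Suppose that at each interior node the sum of the two forces along the path, and every other force, have length at most $\vartheta$. Then
\[
|E_{i_ki_{k+1}}|\le C(\tau_-)\vartheta+C\,2^{-\min(k,\ell-k)}\max_l\bar\tau_{i_l}.
\]
\end{enumerate}
Suppose in addition that all links satisfy the closing condition
\begin{equation}\label{close}
\exp_{x_i}^{-1}x_j=V(F_{ij})+E_{ij}.
\end{equation}
Then there is an immersed domain $\Omega=\bigcup\Omega_i$, depending continuously on the configuration, such that:
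\begin{enumerate}[(a)]\setcounter{enumi}{2}
\item $|N_i-\sum_jF_{ij}-\Phi_r(x_i)|\le C\beta r^2\bar\tau_i$. The piece $\Omega_i$ has volume $\frac{4\pi}3+O(\bar\tau_i)$ and contributes $4\pi+O(\bar\tau_i)$ to the area.
\item For every Killing field $X$ we have $|\sum\ip{N_i}{X(x_i)}|\le Cr\|X\|_\infty\sum|N_i|$, the sums being taken over any component of the graph.
\item If all $N_i$ vanish, then $\partial\Omega$ is smooth and has mean curvature $2$. If $\dist(x_i,x_j)>2+\sqrt{\bar\tau_i}+\sqrt{\bar\tau_j}$ for all distinct non-adjacent nodes, then $\Omega$ is embedded.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: matching.} Put $\xi_{ij}=F_{ij}/|F_{ij}|$ and $t_{ij}=|F_{ij}|\,|\log|F_{ij}||$. Let $S_i$ be the unit sphere of $T_{x_i}M$ with the caps of radius $\arcsin\rho$ around the $\xi_{ij}$ removed. The unknown $Z_i$ at the node $i$ consists of a function $\psi_i\in C^{2,1/2}(S_i)$, a vector $\lambda_i$, and, for each neighbour $j$, a vector $d_{ij}$ and a high function $h_{ij}$. Put
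\[
c_{ij}=\exp_{x_i}\big((1+t_{ij})\xi_{ij}+d_{ij}\big).
\]
For a link oriented from $i$ to $j$, transport a frame with third vector $\xi_{ij}$ from $x_i$ to both $c_{ij}$ and $c_{ji}$. This gives normal coordinates at these two points. In those at $c_{ij}$, form the discs and the neck of Lemma~\ref{neck} with $\tau=|F_{ij}|$, $h^-=h_{ij}$ and $h^+=h_{ji}$.

Near the cap at $\xi_{ij}$, send $\theta\in T_{x_i}M$ to the point with coordinates $\theta-(1+t_{ij})\xi_{ij}$ in the chart at $c_{ij}$. In normal coordinates at $x_i$ this map is $\theta+d_{ij}+O(r^2)$. Patch these maps with $\exp_{x_i}$ by cutoffs supported near the caps, and call the result $\Theta_i$. The \emph{spherical piece} is parametrized by $\Theta_i(\theta+\psi_i(\theta)\mathbf v_i(\theta))$, $\theta\in S_i$. Here $\mathbf v_i$ is a transversal field equal to $\xi_{ij}$ near each cap and to $\theta$ away from the caps. We impose three conditions.
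\begin{itemize}
\item The spherical piece has mean curvature $2+\ip{\lambda_i}{\theta}$.
\item As a vertical graph in the chart at each $c_{ij}$, it has the same Cauchy data on $\{R=\rho\}$ as the corresponding end of the neck.
\item The spherical piece, together with the discs placed at the points $\xi_{ij}+d_{ij}$, has Euclidean barycentre $0$ in $T_{x_i}M$.
\end{itemize}
The constants $t_{ij}$ cancel in the matching. By Lemma~\ref{neck} the system reads
\begin{equation}\label{match}
\mathcal M_i(Z_i)+\mathcal P_i(Z)=0 .
\end{equation}
Here $\mathcal M_i$ is the system obtained for the Euclidean metric and $v^\pm=0$. The term $\mathcal P_i$ involves only $i$ and its neighbours, and is $O(\bar\tau_i)$ in $C^1$.

The round sphere gives $\mathcal M_i(0)=0$. Variations of $(d_{ij},h_{ij})$ produce each Jacobi field on the cap exactly once. Thus $D\mathcal M_i(0)$ is the problem of solving $(\Delta+2)\psi=f-\ip\lambda\theta\mathbf 1_{S_i}$ on $S^2$, with $f$ supported in $S_i$, with prescribed jumps of the Cauchy data across the circles, and with prescribed $\int\psi\,\theta$. This problem is uniquely solvable. The inverse is uniformly bounded, because the admissible arrangements of caps form a compact set.

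The contraction principle in the norm $\sup_i\|Z_i\|$ now gives a unique small solution. It depends continuously on the data, and \eqref{match} shows that $\|Z_i\|\le C\bar\tau_i$. Define $E_{ij}$ by
\[
\exp_{x_i}^{-1}c_{ji}-\exp_{x_i}^{-1}c_{ij}=\exp_{x_i}^{-1}x_j-V(F_{ij})-E_{ij}.
\]
Then
\begin{equation}\label{Eformula}
E_{ij}=(2+2t_{ij})\xi_{ij}+d_{ij}-d_{ji}-V(F_{ij})+O(r^2),
\end{equation}
and \eqref{period} gives (a).

\emph{Step 2: proof of (b).} Apply Step 1 in $\R^3$ to an infinite straight path with constant force $F$. By uniqueness the solution is invariant under the shift, the rotations and the reflections. So $\lambda=0$, $h=0$, and the pieces form a periodic surface of revolution with flux $2\pi|F|$. This is the unduloid. Hence \eqref{Eformula}, without its last term, vanishes for this solution.

The unduloid also solves the system with additional caps on which $v^\pm=0$. One takes as additional discs the pieces of the unduloid centred where its normal has the prescribed directions. This does not change the barycentre.

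Let $Z_k^*$ be these data for the force $F_{i_ki_{k+1}}$ and the side caps at $i_k$. At an interior node they satisfy \eqref{match} up to an error $C(\tau_-)\vartheta$. Indeed, the side necks contribute $O(\vartheta)$ by Lemma~\ref{neck}(ii), and the rest depends smoothly on the metric and on forces of length at least $\tau_-$. Therefore $z_k=\|Z_{i_k}-Z_k^*\|$ satisfies
\[
z_k\le C(\tau_-)\vartheta+\tfrac1{10}(z_{k-1}+z_{k+1}),\qquad 0<k<\ell,
\]
where $z_0$ and $z_\ell$ are replaced by $C\bar\tau_{i_0}$ and $C\bar\tau_{i_\ell}$. With \eqref{Eformula} this proves (b).

\emph{Step 3: the domain and the forces.} If \eqref{close} holds, then $c_{ij}=c_{ji}$ and the two charts coincide. The pieces then form a closed $C^1$ surface that is piecewise $C^2$. Let $\Sigma_i$ be the spherical piece with its half-necks, and let $\Omega_i$ be the region bounded by $\Sigma_i$ and the cones $\Delta$. By Lemma~\ref{neck}, the integral of a smooth function over $\Omega_i$ differs by $O(\bar\tau_i)$ from its value for the unit ball. The same holds for the integral over $\Sigma_i$ of a smooth function of the point and the tangent plane. Moreover $\Omega_i\subset B(x_i,1+C\bar\tau_i|\log\bar\tau_i|)$. Away from their common waist, adjacent pieces lie on opposite sides of $\{z=0\}$. This proves the assertions on volume, area and embeddedness.

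The symmetrized gradient is a bijection from homogeneous quadratic vector fields on $\R^3$ to linear symmetric tensor fields. So each unit $v\in T_{x_i}M$ extends, by adding a quadratic polynomial in normal coordinates, to a field $Y_v=v+O(\beta r^2)$ with $\mathcal L_{Y_v}g_r=r^3Q+O(\beta r^4)$. Here $Q=O(\beta)$ is a quadratic polynomial, linear in $v$ and smooth in $x_i$. Define
\[
2\pi\ip{N_i}{v}=-\int(H-2)\ip{Y_v}{\nu},
\]
where the integral is over the spherical piece and $\nu$ is the outer normal. Then $|N_i|$ is comparable to $|\lambda_i|$, and elliptic regularity completes (e).

For any field $Y$ the divergence theorem gives, with outward normals,
\begin{equation}\label{flux}
\int_{\Sigma_i}\dv_{\Sigma}Y-2\int_{\Omega_i}\dv Y=\int_{\Sigma_i}(H-2)\ip Y\nu+\sum_j\Big(\int_{\Gamma_{ij}}\ip Y{n_\Gamma}-2\int_{\Delta_{ij}}\ip Y{n_\Delta}\Big).
\end{equation}
Take $Y=Y_v$. By Lemma~\ref{neck}(i), the $j$-th bracket is $2\pi\ip{F_{ij}}v+O(\beta r^2\bar\tau_i)$. The left side depends only on $\mathcal L_Yg_r$. It equals $2\pi\ip{\Phi_r(x_i)}v+O(\beta r^3\bar\tau_i+\beta r^4)$, where $\Phi$ is defined by integrating $Q$ over the round sphere and ball. This proves (c).

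For a Killing field $X$ the left side of \eqref{flux} vanishes, and the brackets cancel when summed over a component. Near $x_i$ we have $X=Y_{X(x_i)}+O(r\|X\|_\infty)$. This proves (d).
\end{proof}

\subsection{The frame}\label{sframe}

In this subsection we use the metric $g$. For nearby points $q_a\ne q_b$ let $\xi_{ab}\in T_{q_a}M$ be the unit vector pointing to $q_b$. Displacements $u_a,u_b$ change their distance, to first order, by
\[
\delta_{ab}u=-\ip{u_a}{\xi_{ab}}-\ip{u_b}{\xi_{ba}}.
\]

A single sphere cannot carry many necks, so we replace vertices of high valence by the following figure. A \emph{ring} for vectors $f_1,\dots,f_k\in\R^3$ of sum zero is a closed polygon with rays in the directions $f_l$ attached to it, all divided into links of length $2$. We require that:
\begin{itemize}
\item the figure is embedded and the rays have distinct directions;
\item all angles exceed $85^\circ$, and non-adjacent nodes are at distance more than $2.6$;
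\item the links of the polygon carry positive tensions that balance, at every node, the forces $f_l$ along the rays.
\end{itemize}

\begin{lemma}\label{frame}
There are arbitrarily dense finite sets $\{(q_a,\nu_a)\}$ in the unit tangent bundle $SM$, with symmetric weights $w_{ab}\ge0$, such that the following holds. Call $ab$ an \emph{edge} if $w_{ab}>0$.
\begin{enumerate}[(i)]
\item Edges have length in $(0,1)$, and $\sum_bw_{ab}\xi_{ab}=0$ for each $a$.
\item If $\delta_{ab}u=0$ on all edges, then $u$ is the restriction of a unique Killing field.
\item For each $a$, the non-zero vectors $w_{ab}\xi_{ab}$ have a ring. A \emph{spare ray} of tension zero can be added to it in any direction within $1^\circ$ of $\nu_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi,\psi\ge0$ be continuous and positive exactly on $(0,1)$ and on $(-\frac1{100},\frac1{100})$ respectively, with $\psi$ even. Let $\Theta(q,q')$ be the Jacobian of the exponential map, which is symmetric. On $SM\times SM$ put
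\[
k(a,b)=\chi(\dist(q_a,q_b))\,\psi(\ip{\xi_{ab}}{\nu_a})\,\psi(\ip{\xi_{ba}}{\nu_b})/\Theta(q_a,q_b).
\]
The map $b\mapsto\xi_{ab}$ pushes $k(a,b)\,db$ forward to $c\,\psi(\ip\xi{\nu_a})\,d\xi$, which has mean zero. Take the first $N$ terms of an independent, uniformly distributed sequence in $SM$. Almost surely the sequence is equidistributed, and for each $a$ the $\xi_{ab}$ have distinct longitudes around $\nu_a$. Put
\[
(L_Nu)_a=-\frac1N\sum_bk(a,b)\,\delta_{ab}u\;\xi_{ab}.
\]
This operator is symmetric and annihilates Killing fields.

We claim that $\|u\|_\infty\le C\|L_Nu\|_\infty$ for large $N$ and all $u$ orthogonal to the Killing fields. Otherwise there are such $u^N$ of norm one with $L_Nu^N\to0$. The operator $L_N$ is multiplication by a matrix, which converges uniformly to a positive definite one, plus an average against a continuous kernel. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a continuous $u\ne0$ on $SM$. This limit is orthogonal to the Killing fields and satisfies $\iint k\,(\delta u)^2=0$.

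If $\nu'$ is close to $\nu$, it follows that $u(q,\nu)-u(q,\nu')$ is orthogonal to an open set of directions. So $u$ depends only on $q$, and its tangential component is constant along every geodesic. Near any point $u$ is then determined smoothly by three of its values. Hence $u$ is a Killing field, a contradiction.

The claim gives (ii). The vectors $\frac1N\sum_bk(a,b)\xi_{ab}$ tend to zero uniformly and are orthogonal to the Killing fields. They therefore equal $(L_Nu)_a$ with $\|u\|_\infty\to0$. The weights $w_{ab}=\frac1Nk(a,b)(1+\delta_{ab}u)$ satisfy (i).

For (iii), order the vectors $f_l=w_{ab}\xi_{ab}$ by longitude and put $t_l=t_0-f_1-\dots-f_l$. For a suitable $t_0$, the closed polygon $(t_l)$ converges as $N\to\infty$, uniformly in $a$, to a circle in $\nu_a^\perp$ centred at $0$. Choose positive integers $n_l$ nearly proportional to $|f_l|$, and move $t_0$ to the minimum point of $\sum n_l|t_l|$. This displacement tends to zero, and now $\sum n_lt_l/|t_l|=0$. So the sides $2n_lt_l/|t_l|$ close up. Their tensions $|t_l|$ balance the rays attached at the corners. All angles are within $2^\circ$ of $90^\circ$ or $180^\circ$.

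The projection of the figure to $\nu_a^\perp$ is a convex, nearly circular polygon with outward rays of strictly increasing longitude. Hence the figure is embedded. Seen from the midpoint of a side, the figure stays within $45^\circ$ of $\nu_a^\perp$, so the spare ray can be attached there. Multiplying all $n_l$ by a large even integer gives the required distances.
\end{proof}

We fix such a set, dense enough in terms of $\gamma$ and $g$, and call it the \emph{frame}.

\begin{remark}\label{persist}
Property (ii) persists when the $q_a$ are moved slightly, because the Killing fields remain in the kernel. It says that the map $(w,X)\mapsto(\sum_bw_{ab}\xi_{ab}-X(q_a))_a$ is onto, where $w$ ranges over real weights on the edges and $X$ over Killing fields. Rings persist under small changes of the forces that keep their sum zero. This includes a small tension on the spare ray and a small external force at one node. Indeed, the closing condition $\sum t/|t|=0$, summed over the links, has positive definite derivative in $t_0$.
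\end{remark}

\subsection{Chains and sheets}

Given reference points $\bar x_i$ and forces $\bar F_{ij}$, write $x_i=\exp_{\bar x_i}u_i$, and let $F_{ij}$ be the parallel transport of $\bar F_{ij}+f_{ij}$. Identify tangent spaces by parallel transport along the reference links, and put $f_{ji}=-f_{ij}$. The linearized closing and balancing equations, with data $(\zeta,\omega)$, are
\begin{equation}\label{lin}
u_j-u_i=A_{ij}f_{ij}+\zeta_{ij},\qquad \sum_jf_{ij}=B_iu_i+\omega_i .
\end{equation}
Here $A_{ij}=DV(\bar F_{ij})$. If $\tau=|\bar F_{ij}|$, its eigenvalues are $p'(\tau)$ along the force and $p(\tau)/\tau$ across it. At an interior node of one of the chains or cables defined below, $B_i$ is the linearized holonomy $\pm\mathrm{Rm}(\cdot,V(\bar F))\bar F$ of the incoming link. Thus $|B_i|\le C\beta r^2|\bar F|$. At all other nodes we put $B_i=0$. We write
\[
\zeta^0_{ij}=V(\bar F_{ij})-\exp^{-1}_{\bar x_i}\bar x_j
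\]
for the closing defect of the reference.

A \emph{chain} of tension $\tau$ is a geodesic of length at most $2/r$, divided into $\ell$ equal links that carry tangential forces of length $\tau$. Here $\ell$ is the integer nearest to $\text{length}/p(\tau)$. Thus $\zeta^0$ is constant and tangential, and $\sum|\zeta^0|\le2$. On a chain we put
\[
\|(\zeta,\omega)\|=\sum|\zeta|+\frac\ell\tau\sum_{\text{interior nodes}}|\omega| .
\]
In the next two lemmas, $u_\partial$ is the largest length of the prescribed end values and $\bar u$ is their affine interpolation.

\begin{lemma}\label{chain}
On a chain with unit tangent $\xi$, system \eqref{lin} has a unique solution with given end values. It satisfies
\[
|u-\bar u|\le C\big(\beta u_\partial+\|(\zeta,\omega)\|\big),\qquad |f-t\xi|\le C\frac\tau\ell\big(u_\partial+\|(\zeta,\omega)\|\big),
\]
where $C$ is universal and $\ell p'(\tau)\,t=\ip{u_\ell-u_0-\sum\zeta}{\xi}$.
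\end{lemma}

\begin{proof}
The mean of $f$ is $A^{-1}(u_\ell-u_0-\sum\zeta)/\ell$, and $f$ differs from its mean by at most $\sum|Bu+\omega|$. Since $|A|\le C/\tau$, we get $|u-\bar u|\le C\beta\|u\|_\infty+C\|(\zeta,\omega)\|$. Both estimates follow. So does uniqueness, and the system is square.
\end{proof}

A \emph{site} is a box together with numbers $y_1\in(2+4\gamma)Kr\Z$ and $y_3\in(1+\gamma)\eta\Z$, both in $[-1,1]$. Let $e_1,e_2,e_3$ be the Gram--Schmidt frame of the coordinates. The two reference \emph{cables} of the site are defined, for positive and negative $j$, by
\begin{gather*}
\bar x_0^-=(y_1,0,y_3),\qquad \bar x_0^+=(y_1,0,y_3+\eta),\qquad \bar F_0^\pm=\tau_2e_2,\\
\bar x^\pm_{j+1}=\exp_{\bar x_j^\pm}V(\bar F^\pm_j),\qquad \bar F_j^\pm-\bar F_{j-1}^\pm=-\tau_3\,\xi_j^\pm\,\mathbf 1_J(j).
\end{gather*}
Here $\xi_j^\pm$ is the unit vector at $\bar x_j^\pm$ pointing to $\bar x_j^\mp$, and $J=\{j:rp(\tau_2)|j|\le1-\gamma\}$. We keep the nodes $|j|\le n$, where $n$ is any integer with
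\begin{equation}\label{cut}
1-\eta^2\le rp(\tau_2)\,n\le1 .
\end{equation}
For $j\in J$ we join $\bar x_j^-$ to $\bar x_j^+$ by a chain of tension $\tau_3$, called a \emph{string}. It has $\ell_j\approx\eta/(2r)$ links. The cables and strings form the reference \emph{sheet}.

The recursion advances the geodesic flow in steps of $g$-length about $2r$, perturbed by a load that is $O_\eta(\mu)$ in $C^1$. By Gronwall's lemma the cables converge to $y_2$-lines as $r\to0$. The convergence includes the first derivatives in $y_1$ and the first two difference quotients in $j$. Hence, in parallel frames along the cables,
\begin{equation}\label{xi}
|\xi^\pm_{j+1}-\xi^\pm_j|\le C\beta r,\qquad |\Delta\xi_j^\pm|\le C\beta r^2,
\end{equation}
where $\Delta$ now denotes the second difference. The matrices $A_j^\pm$ have total variation $o(1)$. Let $A^\pm=A_0^\pm$, and let $e$ be the parallel unit field equal to $e_2$ at $j=0$.

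\begin{lemma}\label{sheet}
On a sheet, system \eqref{lin} has a unique solution with given values at the four cable ends. Put
\[
D=\sum_{\rm cables}|\zeta|+\max_{\rm strings}\sum|\zeta|+\frac1{r\tau_2}\sum_{\rm sheet}|\omega|,
\]
and let $t_j$ be the number $t$ of Lemma~\ref{chain} for the $j$-th string. Then, on the cables,
\begin{gather}
|u^\pm-\bar u^\pm|\le C\big(\|\bar u^+-\bar u^-\|_\infty+\beta u_\partial+D\big),\label{s1}\\
|t_j|\le C_\eta r\mu^4(u_\partial+D),\qquad \sum_j|f_j^\pm|^2\le C_\eta\mu^4(u_\partial+D)^2.\label{s2}
\end{gather}
On both end links of either cable,
\begin{equation}\label{s3}
f=\frac{\ip{u_n-u_{-n}-\sum\zeta}{e}}{2n\,p'(\tau_2)}\,e+O\big(r\tau_2(u_\partial+D)\big).
\end{equation}
The vectors $\bar u^+$ and $\bar u^-$ are compared through the frame $e_1,e_2,e_3$. The constants in \eqref{s1} and \eqref{s3} depend only on $\gamma$.
\end{lemma}

\begin{proof}
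It suffices to prove the estimates. Write $\|\cdot\|$ for the maximum norm on the cables. Eliminating the strings by Lemma~\ref{chain} gives
\[
f_j^\pm-f_{j-1}^\pm=-t_j\xi_j^\pm+\tilde\omega_j^\pm,\qquad \sum|\tilde\omega^\pm|\le Cr\tau_2(\beta\|u\|+D),
\]
where $t_j=0$ outside $J$ and
\begin{equation}\label{string}
\ell_jp'(\tau_3)\,t_j=-\sum_\pm\ip{u_j^\pm}{\xi_j^\pm}+O(D)\qquad(j\in J).
\end{equation}
Let $U_j^\pm=\sum_{k<j}f_k^\pm$. Summation by parts gives
\begin{equation}\label{prim}
u_j^\pm=u_{-n}^\pm+A^\pm U_j^\pm+\sum_{k<j}\zeta_k^\pm+o(\|U\|).
\end{equation}
In particular $\|U\|\le C_\eta(\|u\|+D)$.

Let $T$ solve $\Delta T=t$ with $T_{\pm n}=0$. Omitting the signs $\pm$, we have
\[
\Delta(U+T\xi)_j=\tilde\omega_j+T_{j+1}(\xi_{j+1}-\xi_j)-T_{j-1}(\xi_j-\xi_{j-1}).
\]
By \eqref{xi}, the partial sums of the last two terms are $O(\beta r\|T\|)$. So $U+T\xi$ differs from the affine interpolation of its end values by $O(\tau_2G)$, where
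\[
G=D+\beta\|u\|+\beta\|T\|/\tau_2 .
\]
Now \eqref{prim} gives $u^\pm=\bar u^\pm-TA^\pm\xi^\pm+O(G)$. Substituting in \eqref{string},
\[
-\ell_jp'(\tau_3)\,\Delta T_j+T_j\sum_\pm\ip{A^\pm\xi_j^\pm}{\xi_j^\pm}=\sum_\pm\ip{\bar u_j^\pm}{\xi_j^\pm}+O(G)\qquad(j\in J).
\]
The coefficient of $T_j$ is at least $1/\tau_2$, since the strings are nearly orthogonal to the cables. As $T$ is affine outside $J$, the maximum of $|T|$ is attained in $J$. The maximum principle and $\xi^++\xi^-=O(\beta)$ yield
\[
\|T\|/\tau_2\le C(\|\bar u^+-\bar u^-\|+\beta u_\partial+G).
\]
Absorbing the terms of $G$ that contain $\beta$ proves \eqref{s1}, and also $\|T\|\le C\tau_2(u_\partial+D)$.

The bound on $t_j$ follows from \eqref{string} and \eqref{period}. The identity $\sum|f_j|^2=\ip{U_n}{f_{n-1}}-\sum\ip{U_j}{\Delta U_j}$ then gives the rest of \eqref{s2}.

Finally, $U$ is affine up to $O(\tau_2(u_\partial+D))$. The first and the last $\gamma/(4r)$ links carry no strings, so $f$ varies on them by at most $\sum|\tilde\omega|$. Hence $f=U_n/(2n)+O(r\tau_2(u_\partial+D))$ on both end links. Since $A^{-1}=e\otimes e/p'(\tau_2)+O(\tau_2)$, formula \eqref{prim} gives \eqref{s3}.
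\end{proof}

\subsection{Units}

A unit is determined by a site, an integer $n$ as in \eqref{cut}, and points $q_a'$ within $g$-distance $\sigma$ of the $q_a$. It has the following parts.

\emph{Combs.} Let $z$ be one of the four ends of the reference cables, and let $\bn=\pm e_2$ point outwards there. Define $\alpha\approx60^\circ$ by $4\cos\alpha=2+2\gamma$, and put
\[
\bt=\cos\alpha\,e_1+\sin\alpha\,e_3,\qquad \bt^\perp=-\sin\alpha\,e_1+\cos\alpha\,e_3,\qquad P_k=\tau_1\bt+(k-K/2)\tau_2\bn .
\]
The \emph{comb} at $z$ is the image under $\exp_z$ of the polygonal path with sides
\[
V(P_0),V(P_0),V(P_1),V(P_1),\dots,V(P_K),V(P_K)
\]
whose middle vertex is $0$. Its two ends are its \emph{apexes}. For $1\le k\le K$ let $o_k\in T_zM$ be the vertex reached after $2k$ sides. Then
\begin{equation}\label{offset}
o_{k+1}-o_k=4\bt+O(\gamma)e_2+O(\gamma^2).
\end{equation}

\emph{Sheets.} Take $K$ copies of the reference sheet, and identify the cable ends of the $k$-th copy with the nodes $o_k$ of the four combs. We allow the $K$-th copy to be omitted. Let $(\hat u^k,\hat f^k)$ be the solution given by Lemma~\ref{sheet} for the end values $o_k$, with data $(\zeta^0,-\Phi_r)$ on the strings and zero data on the cables. For these data
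\begin{equation}\label{hatD}
D\le2+C\eta/\tau_2\le\beta K .
\end{equation}
We write the displacements and force variations on the $k$-th sheet as $(\hat u^k+u,\hat f^k+f)$. At a cable end, $u$ is thus the displacement of the comb node.

Give the first link of each comb the reference force $P_0$. Determine the others by balancing the cable forces $\bar F+\hat f^k$. They equal $P_k+o(1)$, except that the last two are changed by $O(\tau_2)$ if a sheet is omitted.

\emph{Ropes.} At the upper apex of a comb consider the three directions
\begin{equation}\label{dirs}
\bt+\bt^\perp+\tfrac\gamma8\bn,\qquad \bt-\bt^\perp+\tfrac\gamma8\bn,\qquad \bn+\tfrac1{10}\bt .
\end{equation}
At the lower apex replace $\bt$ by $-\bt$. For each of the resulting $24$ directions choose a different frame vertex $a$, depending only on the site. We require that the geodesic from the apex to $q_a'$ has $g$-length between $\gamma/4$ and $\gamma/2$, starts within an angle $\gamma^2$ of the given direction, and ends within $\gamma^2$ of $-\nu_a$. This is possible because the frame is dense and $\sigma,\eta$ are small. These geodesics are the \emph{ropes}.

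The force $P_K=\tau_1(\bt+\frac\gamma2\bn)$ is a positive combination of the vectors \eqref{dirs}, and likewise $-P_0$ at the lower apex. So each apex is balanced by rope tensions between $c\tau_1$ and $C\tau_1$.

\emph{The frame.} By Remark~\ref{persist} there are weights $w'_{ab}$ and a Killing field $\bar X$ such that $\tau_0\sum_bw'_{ab}\xi_{ab}$, plus the force of the rope at $a$ if there is one, equals $\bar X(q_a')$. The quantities $w'-w$ and $\bar X/\tau_0$ are small with $\sigma$ and $w_1$. Place the corresponding ring at each vertex by the exponential map of $g_r$, with a \emph{marked node} at $q_a'$ carrying the external force $-\bar X(q_a')$. A rope uses the spare ray. Replace each edge and each rope by a chain of the assigned tension between the appropriate ring nodes or apex. We call these chains \emph{thick}.

The reference has the following defects. On each comb $\sum|\zeta^0|=O(1/K)$, and on the rings $|\zeta^0|=O(\tau_0|\log\tau_0|)$. The directions of the thick chains differ by $O(r)$ from those of the edges and ropes. Hence the force imbalances $\omega^0$ at the nodes of the rings and combs have total size $O(r)$.

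The \emph{linear system of the unit} is \eqref{lin} with one more unknown, a Killing field $X'$. Its value is added to the right side of the second equation at the marked nodes. We also require the values of $u$ at the marked nodes to be orthogonal to the restrictions of all Killing fields. The system is square.

Let $\mathcal B$ be the compact convex set of data satisfying the following conditions. Here $C_0$ is a universal constant, and $C_1$ is a constant chosen after $\tau_0$ and before $\eta$.
\begin{enumerate}[(B1)]
\item $|\zeta|\le\sqrt{\tau_0}$ on every link.
\item $\|(\zeta,\omega)\|\le C_1\eta^{3/2}$ on every string.
\item $\sum|\zeta|+(r\tau_2)^{-1}\sum|\omega|\le C_0\beta$ on every cable, the second sum being over interior nodes.
\item $\|(\zeta,\omega)\|\le C_1$ on every thick chain, $\sum|\zeta|\le C_1$ on every comb, and $\sum|\omega|\le C_1r$ over all rings and combs.
\end{enumerate}
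These conditions imply $D\le C\beta$ on every sheet.

\begin{lemma}\label{unit}
The linear system of the unit is uniquely solvable. There is $\Lambda$, independent of $\eta$ and $r$, such that $|u|\le\Lambda$ at every node for all data in $\mathcal B$. Moreover $|f|\le C_\eta r$ on thick chains and combs, and $|f|\le C\tau_0^{3/2}$ on rings.
\end{lemma}

\begin{proof}
Consider any solution with data in $\mathcal B$. Let $S$ be $1$ plus the maximum of $|u|$ on the rings and combs. By Lemma~\ref{chain} and \eqref{s3}, $f=O_\eta(rS)$ on the thick chains and on the end links of the cables. The balancing equations give the same bound on the combs. They also show that $f$ is constant around each ring up to $O_\eta(rS)$.

Sum the first equation of \eqref{lin} around a ring. Since $\sum A\ge c/\tau_0$, we get $|f|\le C\tau_0^{3/2}+o(S)$ there. Hence $u$ varies by at most $C+o(S)$ on each ring and each comb. Let $u^*$ consist of the values of $u$ at the marked nodes and at one node of each comb.

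By \eqref{s3}, the upper cables together exert on their two combs the force variations
\[
\pm\kappa\,(\delta^+u^*+\varkappa^+)\,e+O(r\tau_1S).
\]
Here $\kappa>0$, $|\varkappa^+|\le C+o(S)$, and $\delta^+u^*$ is the $e$-component of the relative displacement of these combs. The same holds for the lower cables. Modify $u^*$ on two of the combs, by at most $C+o(S)$, to obtain $v$ with $\delta^\pm v=\delta^\pm u^*+\varkappa^\pm$.

Sum the balancing equations over each ring and each comb, and pair the result with $v$. The field $X'$ drops out. By Lemma~\ref{chain},
\[
\sum_{\text{thick chains}}\frac{(\delta v)^2}{r\ell\,p'(\tau)}+\frac\kappa r\sum_\pm(\delta^\pm v)^2\le\big(C+o(S)+C'\tau_0S\big)|v|,
\]
where $\delta v$ is the first variation of the length of the chain, and $C'$ does not depend on $\tau_0$ or $C_1$.

By Lemma~\ref{frame}(ii), the edges control $v$ at the rings. Three independent ropes then control it at each comb. So the first sum is at least $c|v|^2/|\log\tau_0|$, with $c$ independent of $\tau_0$ and $C_1$. Since $S\le|v|+C+o(S)$ and $\tau_0|\log\tau_0|$ is small, $S$ is bounded independently of $\eta$ and $r$. Lemmas~\ref{chain} and \ref{sheet} bound $u$ elsewhere. In particular the solutions with zero data form a bounded set, so the system is invertible.
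\end{proof}

\subsection{Selection of the units}

The \emph{segments} of a unit are its edges $q_a'q_b'$ and its ropes. Enlarge $\Lambda$ so that the reference rings and thick chains lie within $\Lambda$ of the corresponding vertices and segments.

\begin{lemma}\label{select}
There is a family of units at distinct sites, with $\mathcal N$ nodes in total, such that:
\begin{enumerate}[(i)]
\item the edges $q'_aq'_b$ of all the units are at $g$-distance at least $\sigma$ from all their reference sheets;
\item two segments without a common end point are at distance more than $4\Lambda+10$;
\item $|\frac{4\pi}3r^3\mathcal N-m|\le C\eta r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Discard the sites whose $y_2$-line passes within $g$-distance $10\sigma$ of an edge of the fixed frame. In each box they correspond to a set of area $O(\sigma)$ in the $(y_1,y_3)$-plane. So they form a fraction at most $\gamma$ of all sites, and (i) holds for the others. At each remaining site choose $n$ and all the $q_a'$ independently and uniformly.

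Consider two segments whose initial points are given, at $g$-distance $d$, and whose terminal points are independent with bounded densities. The probability that they come within $g$-distance $\varrho$ is at most $C\varrho/d$. To see this, assume $\varrho\le d/3$. One of the two segments then enters the $\varrho$-neighbourhood of the other at distance at least $d/3$ from its own initial point. Seen from that initial point, the part of the neighbourhood at distance between $t$ and $2t$ subtends a solid angle $O(\varrho/t)$. Now sum over dyadic $t$.

We apply this with $\varrho=(4\Lambda+10)r$, orienting ropes away from their apexes. There are at most $C/(K\eta r)$ sites. If one of the two initial points is a frame vertex, then $\mathbb E\,d^{-1}\le C$. If they are distinct apexes of one unit, then $d\ge cKr$.

It remains to consider apexes of different units. The combs are arranged in $O(1/\eta)$ \emph{rows}, according to their box, height and side. In a row, the reference cables are $(2+4\gamma+O(\beta))K$ apart in the direction $e_1$. By \eqref{offset}, a comb has width $(2+2\gamma+O(\gamma^2))K$ in that direction. So, given an apex, the apexes of the other units in any row can be numbered so that the $k$-th has $d\ge d_k=ckKr$. By \eqref{cut}, its $y_2$-coordinate is uniformly distributed on about $\eta^2/(2r)$ points, about $2r$ apart. Hence
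\[
\sum_k\mathbb E\,d^{-1}\le C\sum_{k\le C/(Kr)}\min\Big\{\frac1{d_k},\ \frac1{\eta^2}\log\Big(2+\frac{\eta^2}{d_k}\Big)\Big\}\le\frac{C|\log\eta|}{Kr}.
\]
Altogether, a given unit takes part in a violation of (ii) with probability at most $C|\log\eta|/(K\eta)\le\gamma$. Fix an outcome in which at most a fraction $\gamma$ of the units do so, and discard those.

At least $(1-C\gamma)|M|/(4K\eta r)$ units remain, each with at least $(1-C\gamma)K\eta/(2r^2)$ nodes. Thus
\[
\tfrac{4\pi}3r^3\mathcal N\ge(1-C\gamma)\tfrac\pi6|M|>m,
\]
by the choice of $\gamma$. Pass to a minimal subfamily with $\frac{4\pi}3r^3\mathcal N\ge m$. The number of its units tends to infinity as $r\to0$. Now omit the $K$-th sheet in one unit after another until this inequality fails. Each omission changes $r^3\mathcal N$ by an amount comparable to $\eta r$, which gives (iii).
\end{proof}

\subsection{Conclusion of the proof}

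Fix the family of Lemma~\ref{select}. We apply Proposition~\ref{glue} at the scale $r(1+s)$, where $|s|\le C_2\eta^{1/2}r$. In doing so we rescale the forces and the vectors $E,N$ so that they keep their lengths. Put
\[
\phi_i=N_i-\sum_jF_{ij}-\Phi_r(x_i),\qquad \mathcal V=\sum_i\big(\vol\Omega_i-\tfrac{4\pi}3\big),
\]
with volumes measured at the scale $r(1+s)$. We shall solve
\begin{align}
\exp^{-1}_{x_i}x_j&=(1+s)\big(V(F_{ij})+E_{ij}\big),\label{f1}\\
\sum_jF_{ij}+\Phi_r(x_i)+\phi_i&=X_i,\label{f2}\\
r^3(1+s)^3\big(\tfrac{4\pi}3\mathcal N+\mathcal V\big)&=m.\label{f3}
\end{align}
At a marked node, $X_i$ is the parallel transport of $X(q'_a)$, where $X=\bar X+X'$ is the Killing field of its unit. Elsewhere $X_i=0$.

Let $\mathcal K$ be the product of the sets $\mathcal B$ of all the units and the interval of $s$. By Lemma~\ref{unit}, each point of $\mathcal K$ determines a configuration. Write $(\tilde u,\tilde f)$ for its total deviation from the reference, including $(\hat u^k,\hat f^k)$. By Lemmas~\ref{chain} and \ref{sheet},
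\begin{equation}\label{total}
\begin{aligned}
&\tilde u=O_\eta(1),\quad \textstyle\sum|\tilde f|^2=O_\eta(\mu^4)&&\text{on cables},\\
&\tilde u=O_\eta(1/\mu),\quad \tilde f=O_\eta(r\mu^4)\,\xi+O_\eta(r^2)&&\text{on strings}.
\end{aligned}
\end{equation}
So every force agrees with its reference value up to a relative error $O(\sqrt{\tau_0})$.

\emph{Step 1: the gluing errors.} Let $\mathcal G\subset\mathcal K$ be the closed set on which the configuration is admissible and satisfies the hypothesis of Proposition~\ref{glue}(b) with
\[
\vartheta=r^{3/2}\text{ on thick chains},\qquad \vartheta=3\tau_2\text{ on combs},\qquad \vartheta=3\tau_3\text{ on cables}.
\]
On $\mathcal G$, parts (a) and (b) bound each $|E_{ij}|$ by a fixed number of size $O(\tau_0)$. The sum of these numbers is $O(\tau_0)$ on a thick chain or a cable, and $O(\tau_2)$ on a string. On a comb it is at most $C$, because $K\tau_2=\gamma\tau_1$.

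On the closed subset of $\mathcal G$ where \eqref{f1} holds, part (c) gives $|\phi_i|\le C\beta r^2\bar\tau_i$. Each unit has $\sum\bar\tau_i\le C/r$, and there are at most $C\eta^{1/2}/r$ units. So (c) also gives $|\mathcal V|\le C\eta^{1/2}r^{-2}$.

By Tietze's theorem, extend $E$, $\phi$ and $\mathcal V$ from these closed sets to continuous functions on $\mathcal K$ obeying the same bounds. We use the extensions in \eqref{f1}--\eqref{f3}.

\emph{Step 2: a fixed point.} Solving \eqref{f3} for $s$ and using Lemma~\ref{select}(iii) gives a value with $|s|\le C\eta^{1/2}r$. This fixes $C_2$. Equations \eqref{f1} and \eqref{f2} say that $(u,f,X')$ solves the linear system of each unit with the data
\begin{align*}
\zeta'&=\zeta^0+E+s(V(F)+E)+\big[V(\bar F+\tilde f)-V(\bar F)-A\tilde f\big]+O_\eta(r^2\mu^{-3}),\\
\omega'&=\omega^0-\phi-\Phi_r(x)+\mathfrak h .
\end{align*}
On the strings one must subtract $(\zeta^0,-\Phi_r(\bar x))$, which is already accounted for in $(\hat u^k,\hat f^k)$. The term $\mathfrak h$ is the part of the holonomy not contained in $B$. It is $O_\eta(r^2)$ on rings and combs. At an interior node $j$ of a chain or cable of tension $\tau$,
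\[
|\mathfrak h_j|\le Cr^2(1+|\tilde u_j|)\big(|\tilde f_{j-1}|+\tau|\tilde u_j-\tilde u_{j-1}|\big)+o(r^2\tau).
\]

We check that $(\zeta',\omega')\in\mathcal B$. By \eqref{total} and \eqref{lin}, on each chain or cable we have $(1+|\tilde u|)|\tilde f|=o(\tau)$ and $\sum|\tilde u_j-\tilde u_{j-1}|=o(1/r)$. Thus $\sum|\mathfrak h|=o(r\tau)$. The same bound holds for what remains of $\Phi_r$, which is $O_\eta(r^4/\mu)$ on strings and $O(r^3)$ elsewhere.

The square bracket is $O(\tau_0)$ on rings, and $O_\eta(r^2)$ on thick chains and combs. Its sum over a cable is $o(1)$. On a string, \eqref{period} and \eqref{total} bound it by
\[
C_\eta\Big(\frac{(r\mu^4)^2}{\tau_3}+\frac{r\mu^4\cdot r^2}{\tau_3^2}+\frac{r^4}{\tau_3^2}\Big)=o(r).
\]
So all these terms contribute $o(1)$ to the norms on chains, cables and combs in (B2)--(B4), and $o(r)$ to the last sum in (B4).

The bounds on the remaining terms do not involve $C_0$, $C_1$ or $\Lambda$. On a string, $E$, $s$ and $\phi$ contribute $O(\tau_2)$, $O(\eta^{3/2})$ and $O(\eta^2)$. On a cable they contribute $O(\tau_0)$, $O(\eta^{1/2})$ and a universal multiple of $\beta$. The bounds of Step 1 and those on $\zeta^0$ and $\omega^0$ give (B4). On every link $|\zeta'|=O(\tau_0|\log\tau_0|)$. Hence (B1)--(B4) hold if $C_0$ and $C_1$ are large enough.

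We have defined a continuous map of $\mathcal K$ into itself, and Brouwer's theorem gives a fixed point. At this point \eqref{f1} shows that the configuration is admissible, and \eqref{f2} shows that it belongs to $\mathcal G$. So $E$ has its true value. Then $\phi$ and $\mathcal V$ have their true values too, and $N_i=X_i$.

Proposition~\ref{glue}(d), applied to one unit, now gives $\sum_a|X(q_a')|^2\le Cr\|X\|_\infty^2$. By the uniqueness in Lemma~\ref{frame}(ii), $X=0$. Thus all $N_i$ vanish. For the metric $g$, the immersed domain $\Omega$ has volume $m$, mean curvature $2/(r(1+s))=2/r+O(1)$, and area $(3+o(1))m/r$.

\emph{Step 3: embeddedness.} By Proposition~\ref{glue}(e), it suffices to show that non-adjacent nodes are at distance at least $2+\gamma$. For two interior nodes of strings, any lower bound greater than $2$ and independent of $r$ is enough.

\emph{Junctions.} Along a path of $O_\eta(1)$ links, each link equals $V(\bar F)$ up to $O(\sqrt{\tau_0})$. Consider the following reference figures: a ring with its chains; the three ropes at an apex; a comb with one rope and one cable; a cable with one string. In each of them non-adjacent nodes are at distance at least $2.5$, and at least a fixed multiple of their distance in the graph. For rings this is Lemma~\ref{frame}(iii). For the others it follows from \eqref{dirs} and the near orthogonality of comb, cable and string. So these figures cause no collision near the junction.

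Further out, two segments with a common end diverge, while $|u|\le\Lambda$. All other pairs of rings and thick chains are separated by Lemma~\ref{select}(ii). Lemma~\ref{select}(i) keeps the rings and the chains along edges away from all sheets and combs.

\emph{Strings of one sheet.} By Lemma~\ref{chain} and (B2), on a string we have $\tilde u=u^{\rm I}+u^{\rm II}+O(\eta^{3/2})$. Here $u^{\rm I}$ is the solution with the given end values and zero data, and $u^{\rm II}$ is the solution with zero end values and data $(\zeta^0,-\Phi_r)$. The constant tangential datum $\zeta^0$ affects only $t$. Up to $O_\eta(r)$, the field $\mu u^{\rm II}$ solves a linear ordinary differential equation along the geodesic, with coefficients that are uniformly Lipschitz for $g$. Hence, in any ball of radius $O_\eta(1/\mu)$, the field $u^{\rm II}$ has the same value on all strings up to $o(1)$. We extend it by zero to the cables.

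At the fixed point $\zeta=o(1)$ on each cable link with index in $J$, by Proposition~\ref{glue}(b). With \eqref{total}, this shows that the end values of neighbouring strings differ by $o(1)$. So do their fields $u^{\rm I}$, which change by $o(1)$ along such a ball.

The Jacobi field along a string with end values $e_2$ is $e_2+O(\eta^2)$, and $\ip{e_2}{\xi}=O(\eta)$. So neighbouring reference strings are locally parallel, at distance $p(\tau_2)+O(\eta^2)$. Nodes on different strings of one sheet are therefore at distance at least
\[
p(\tau_2)-C\eta^{3/2}\ge2+c\,\eta^{3/2}|\log\eta| .
\]

\emph{Different sheets.} Sheets in different boxes, or with different $y_3$, are at $g$-distance at least $c\eta$. Otherwise it suffices to look at a ball of radius $O_\eta(1/\mu)$. There the reference sheets lie, up to $o(1)$, in parallel planes with unit normal $\mathbf e=e_1+O(\beta)$, at least $(2+4\gamma-C\beta)K$ apart. By \eqref{total}, (B3) and the preceding discussion, the displacement $\tilde u^k$ of each sheet is constant in the ball up to $O(\beta)$.

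Apply \eqref{s1} and Lemma~\ref{chain} to $\tilde u^{k+1}-\tilde u^k$. The data $(\zeta^0,-\Phi_r)$ cancel, so $D\le C\beta$. By (B1), the end values are given by \eqref{offset} up to $O(\sqrt{\tau_0})$, and those of the upper and lower cables agree up to $O(\beta)$. Apply the same estimates to $\tilde u^k$ itself, using \eqref{hatD} and $\Lambda\le\beta K$. We obtain
\[
\ip{\tilde u^{k+1}-\tilde u^k}{\mathbf e}=2+2\gamma+O(\gamma^2),\qquad |\ip{\tilde u^k-u^{\rm II}}{\mathbf e}|\le(1+\gamma+O(\gamma^2))K .
\]
The offsets of the comb nodes obey the second bound as well. So the sheets of one unit are at least $2+\gamma$ apart. The sheets and combs of different units are at least $\gamma K$ apart.

\emph{Ropes against sheets and combs.} A rope stays in its box, and $|y_2|$ increases along it at a rate of at least $\gamma/20$. So it avoids all strings. It leaves $\{|y_2|\le1+\eta^2\}$ after a $g$-length $O(\eta^2)$, and can therefore meet only cables and combs of its own row.

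By \eqref{offset} and \eqref{s1}, these lie within height $(2\sin\alpha+O(\gamma^2))K$ of the almost horizontal surface swept out by the reference cables. The rope starts at that height, up to $O(\gamma^2K)$. By \eqref{dirs} it moves away from the surface with slope at least $1/20$. It is thus clear of the layer after a length $O(\gamma^2K)$. Within that distance of its apex there is no cable or comb of another unit. Its own comb and cables were treated among the junctions.

Hence $\Omega$ is embedded. Every small $r$ is allowed, and taking $r=2/H$ proves Theorem~\ref{A}. \qed

\section{Generic non-degeneracy and proof of Theorem \ref{B}}

Let $\Omega$ be a CMC domain, and let $L=\Delta+|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)$ be the Jacobi operator of $\partial\Omega$. The domain is \emph{volume-nondegenerate} if $w=0$ is the only function such that $\int_{\partial\Omega}w=0$ and $Lw$ is constant. We use the following result, restated for wells at $0$ and $1$.

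\begin{theorem}[Pacard and Ritor\'e \cite{PR}]\label{thPR}
Let $\Omega$ be a volume-nondegenerate CMC domain of volume $m$. For all small $\eps$, problem \eqref{AC} has a solution $u_\eps$, and $u_\eps\to\mathbf 1_\Omega$ locally uniformly in $M\setminus\partial\Omega$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{B}]
Among the metrics of volume greater than $m$, let $\mathcal O_k$ be the set of those that admit a volume-nondegenerate CMC domain of volume $m$ and area greater than $k$. It is open by the implicit function theorem.

To prove that it is dense we use a conformal perturbation, as in \cite{IMN}. Given $g$, Theorem~\ref{A} provides a CMC domain $\Omega$ of volume $m$ and area greater than $k$. Let $f_1$ be a smooth function equal to $\dist(\cdot,\partial\Omega)^2$ near $\partial\Omega$. Let $f_2\ge0$ be smooth, non-zero and compactly supported in $\Omega$. For small $t$ choose $s(t)=O(t)$ so that $\Omega$ has volume $m$ in the metric
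\[
g_t=e^{2tf_1+2s(t)f_2}g .
\]
The induced metric and the second fundamental form of $\partial\Omega$ do not change, while $L$ becomes $L-4t$. The compression of $L$ to the functions of mean zero has discrete spectrum. So $g_t\in\mathcal O_k$ for all small $t\ne0$.

The set $\bigcap_k\mathcal O_k$ is therefore residual. For a metric in this set, apply Theorem~\ref{thPR} to a sequence of volume-nondegenerate domains whose areas tend to infinity. Solutions with different limits are distinct for small $\eps$.
\end{proof}

\end{document}
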